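# Randomized Reductions to Total Search Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a total NP search problem is NP-hard under deterministic reductions, then NP = coNP. For randomized reductions no collapse is known; Mahmoody and Xiao showed that SAT would then have an instance checker. We prove that no relativizing argument can derive a collapse. There is an oracle relative to which the polynomial hierarchy is infinite, and yet UEOPL, and hence each of CLS, PLS, PPAD and TFNP, contains a problem that is NP-hard under randomized reductions.

Our reduction has one-sided error and makes two nonadaptive queries. Both features are optimal, since zero error or a single query collapses the hierarchy in every relativized world. The construction can be described in terms of the distinction, studied by Cai, Hemaspaandra and Wechsung, between machines that always give an answer and machines that never give conflicting answers.

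## 1 Introduction

A theorem saying that a problem is not NP-hard is only as strong as the class of reductions it excludes. The best-known such theorem concerns TFNP, the class of NP search problems in which every instance has a solution. If SAT reduces deterministically to a problem in TFNP, then NP = coNP [JPY88, MP91]. This is the standard reason for studying Nash equilibria and local optima through classes such as PPAD and PLS.

The proof guesses the answers to the reduction's queries, verifies them, and reads off the result. It fails when the reduction tosses coins. A randomized reduction promises to be correct, with high probability, for each fixed way of solving the search problem. It promises nothing if the solutions are chosen after the coins have been seen. So the following question arises.

> If a problem in TFNP is NP-hard under randomized reductions, must the polynomial hierarchy collapse?

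Mahmoody and Xiao [MX10] studied this hypothesis. Using a theorem of Beigel, they showed that it gives SAT an instance checker in the sense of Blum and Kannan [BK95]. To our knowledge this is still the strongest known consequence; see also [HNY17]. For several neighboring problems a collapse does follow. Examples are reductions to statistical zero knowledge [MX10], nonadaptive reductions to average-case NP problems [BT06], and reductions of constant adaptivity to collision finding [HMX10]. Recent work on randomized reductions in this area compares subclasses of TFNP with one another [Kis26, FGG+26].

We settle the relativized form of the question, in the negative.

> There is an oracle relative to which the polynomial hierarchy is infinite and a problem in UEOPL is NP-hard under randomized reductions that make two nonadaptive queries and have one-sided error.

UEOPL [FGMS20] is contained in CLS, PLS and PPAD, so the result applies to these classes too. It does not decide the unrelativized question. It shows that any proof of a collapse, to any level of the hierarchy, must fail to relativize.

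Related notions appear in the work of Cai, Hemaspaandra and Wechsung [CHW99]. They call a nondeterministic machine *overproductive* if it always gives some answer, and *underproductive* if it never gives conflicting answers. They extend the Karp–Lipton Theorem to machines that are overproductive for every oracle but underproductive only for the intended one. The central step is that a machine giving conflicting answers is exposed by a consistency test on triples of answers.

Our reduction resembles that test. A machine that guesses a solution of a UEOPL instance, and outputs a label attached to it, is overproductive for every oracle. To each NP statement we attach a family of such instances and a system of equations, each on three labels. If the statement is false, every instance has just one solution, and the labels satisfy the equations. If it is true, its witnesses create many further solutions, and every way of choosing among them violates a constant fraction of the equations. The test in [CHW99] quantifies over all triples, but here it suffices to sample one.

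The difficulty is to keep the hierarchy infinite. Aaronson, Ingram and Kretschmer [AIK22] code hard facts into an oracle so that a quantum machine can read them, while the oracle looks random to constant-depth circuits. We follow their general plan, but our code cannot look random, since an NP oracle can solve every TFNP problem. We show instead that it looks like a second code, each bit of which can be computed with few queries.

We also use three familiar devices:

- the local indistinguishability of satisfiable and random systems of parity equations [Gri01, BHR05, Sch08];
- the two-prover test that compares a constraint with one of its variables [FRS94];
- the reduction from parity to connectivity [FSS84].

Section 2 gives definitions and the known results that we need. Section 3 constructs the oracle and the reduction. Section 4 proves that the hierarchy is infinite. Section 5 shows that the reduction is optimal and draws some consequences.

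## 2 Solvers and Randomized Reductions

A problem in $\mathrm{TFNP}^A$ is a polynomially balanced relation $R\in \mathrm P^A$ such that for each $x$ some $y$ satisfies $R(x,y)$. A *solver* for $R$ is any function $O$ with $R(x,O(x))$ for all $x$. Every machine has a polynomial clock that does not depend on its oracles.

**Definition 2.1** Let $0\le a<b\le 1$. An *$(a,b)$-reduction* from a language $L$ to $R$, relative to $A$, is a probabilistic polynomial-time machine with oracles $A$ and $O$ such that, for every solver $O$ for $R$,

1. each $u\in L$ is accepted with probability at least $b$, and
2. each $u\notin L$ is accepted with probability at most $a$.

It has *one-sided error* if $a=0$. It is *nonadaptive* if it forms all its queries to $O$ before seeing any answer from $O$.

Since the solver is a fixed function, repeated runs are independent trials. So any constant gap can be amplified to exponentially small error, preserving nonadaptivity and one-sidedness.

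**Definition 2.2** [FGMS20] An instance of UniqueEOPL consists of circuits $S,P:\{0,1\}^m\to\{0,1\}^m$ and an integer-valued circuit $V$, with $P(0^m)=0^m\ne S(0^m)$ and $V(0^m)=0$. A solution is one of the following.

1. A point $x$ with $P(S(x))\ne x$.
2. A point $x\ne 0^m$ with $S(P(x))\ne x$.
3. A point $x$ with $S(x)\ne x$, $P(S(x))=x$ and $V(S(x))\le V(x)$.
4. Points $x\ne y$ with $S(x)\ne x$ and $S(y)\ne y$, such that $V(x)=V(y)$ or $V(x)<V(y)<V(S(x))$.

In $\mathrm{UniqueEOPL}^A$ the circuits may have gates for $A$. Malformed instances are given a trivial solution, so the problem is total for every $A$. It is the defining complete problem of $\mathrm{UEOPL}^A$. The inclusions of UEOPL in CLS, PLS and PPAD relativize.

Circuits below have unbounded fan-in AND and OR gates, with negations at the inputs. We use two known theorems about them.

**Theorem 2.3** [Bra10] *For every $d$ there is a $C$ such that the following holds. If $k\ge(\log (s/\varepsilon))^C$, then the acceptance probability of a circuit of depth $d$ and size $s$ under any $k$-wise independent distribution is within $\varepsilon$ of its acceptance probability under the uniform distribution.*

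Call a read-once formula *regular* if all gates on the same level have the same type and fan-in.

**Theorem 2.4** [HRST17] *For every $d\ge 2$ there is a $\delta>0$ such that, for infinitely many $M$, there is a regular read-once formula $F$ of depth $d$ on $M$ variables with the following property. Every circuit of depth $d-1$ and size at most $2^{M^\delta}$ agrees with $F$ on at most a $\frac12+o(1)$ fraction of the inputs.*

We also need a sparse system of equations. A *system on $N$ variables* is a list $H$ of $8N$ triples $(i(j,1),i(j,2),i(j,3))\in[N]^3$. For $s\in\{0,1\}^N$, define $Hs\in\{0,1\}^{8N}$ by
$$(Hs)_j=s_{i(j,1)}\oplus s_{i(j,2)}\oplus s_{i(j,3)}.$$
The next fact is standard.

**Proposition 2.5** *For all large $N$ there is a system $H$ on $N$ variables such that, for uniform $s$, the string $Hs$ is $\lfloor\sqrt N\rfloor$-wise independent.*

**Proof** It suffices that no nonempty set of at most $\sqrt N$ rows sum to zero over GF(2). Choose all indices independently and uniformly. If $h$ rows sum to zero, their $3h$ indices can be split into pairs of equal indices. There are at most $(3h)^{3h/2}$ pairings, and each succeeds with probability $N^{-3h/2}$. So the expected number of such sets is at most
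$$\sum_{1\le h\le\sqrt N}\Big(\frac{8eN}{h}\Big)^h\Big(\frac{3h}{N}\Big)^{3h/2}\le\sum_{h\ge1}\big(114\,N^{-1/4}\big)^h,$$
which is less than 1 for large $N$. $\Box$

For each $\ell\ge 1$ fix a system on $2^\ell$ variables, with this property whenever possible.

## 3 The Oracle and the Reduction

This section and the next prove our main result.

**Theorem 3.1** *There is an oracle $A$ such that*

1. *every language in $\mathrm{NP}^A$ has a nonadaptive two-query $(0,\frac1{16})$-reduction to $\mathrm{UniqueEOPL}^A$, and*
2. *$\Sigma_k^{\mathrm p,A}\ne\mathrm{PH}^A$ for every $k$.*

We choose $A$ at random and show that each part holds with probability one.

We first fix a complete set. Regard a string $u$ of length $\ell\ge1$ as a padded description of a nondeterministic oracle machine and an input. Call $w\in\{0,1\}^\ell$ a *witness* for $u$, relative to $A$, if that machine accepts within $\ell$ steps along the path $w$. Checking a witness takes at most $\ell$ queries, each of length at most $\ell$. The set $K^A$ of strings that have a witness is many-one complete for $\mathrm{NP}^A$.

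The oracle has two parts. The first is a uniformly random set $B$, stored by putting $0x$ in $A$ exactly when $x\in B$. The second consists of one *table* for each nonempty string $u$. Each bit of the table is stored at its own string beginning with 1. This string is computable in polynomial time from $u$ and the address of the bit, and its length exceeds $|u|^2$. No other string is in $A$.

We now describe the table of $u$. Put $\ell=|u|$ and $N=2^\ell$, and let $H$ be the fixed system on $N$ variables.

*Questions.* There are $9N$ questions, one for each variable and one for each equation. For $s\in\{0,1\}^N$ and a question $q$, define $a_q(s)\in\{0,1\}^3$ as follows. It is $(s_i,0,0)$ if $q$ is variable $i$, and it is $(s_{i(j,1)},s_{i(j,2)},s_{i(j,3)})$ if $q$ is equation $j$.

*Lines.* The set of line names is
$$\mathcal L=\{0\}\cup\big(\{0,1\}^\ell\times[2^{8\ell}]\big).$$
Line 0 is the *main line*, and it is always active. The other lines are *decoys*. The decoy $(w,h)$ is active exactly when $w$ is a witness for $u$.

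*The secret.* The secret of $u$ consists of the following independent, uniformly distributed objects:

- strings $s\in\{0,1\}^N$ and $c'\in\{0,1\}^{8N}$;
- for each question $q$, permutations $\pi_{q,1},\dots,\pi_{q,N}$ of $\mathcal L$;
- for each question $q$ and each $t\in \mathcal L$, a string $y_{q,t}\in\{0,1\}^3$.

We let $\pi_{q,0}$ be the identity. The secrets of different strings are independent of one another and of $B$.

*The two modes.* A table has a right-hand side $c\in\{0,1\}^{8N}$ and, for each question, a label for each line. The decoy $t$ always has label $y_{q,t}$. The rest depends on the mode.

- In a *planted* table, $c=Hs$, and the main line of question $q$ has label $a_q(s)$.
- In a *scrambled* table, $c=c'$, and the main line of question $q$ has label $y_{q,0}$.

*Contents.* For each question $q$ there is a graph on the nodes $\{0,\dots,N\}\times \mathcal L$. An active line $t$ is the path
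$$(0,\pi_{q,0}(t)),\ (1,\pi_{q,1}(t)),\ \dots,\ (N,\pi_{q,N}(t)).$$
The table stores $H$ and $c$. For each question and node, it also stores a successor, a predecessor and a label. A node with no successor, or no predecessor, stores itself in that place. The last node of an active line stores the label of that line, and every other node stores $000$.

The oracle $A$ is now defined by one rule.

**Condition 3.2** *The table of $u$ is planted if $u\notin K^A$, and scrambled if $u\in K^A$.*

The witnesses of $u$ depend only on $B$ and on the tables of strings shorter than $u$. So this is a valid definition by induction on $|u|$.

For a question $q$, let $I_{u,q}$ be the following instance of $\mathrm{UniqueEOPL}^A$. Encode the nodes as bit strings, with $(0,0)$ as the all-zero string. The circuits $S$ and $P$ read the successor and predecessor from the table, and $V(j,t)=j$. A string that encodes no node is fixed by $S$ and $P$ and has potential 0. The instance can be written down in polynomial time from $u$ and $q$. By the *label of a solution* we mean the label stored at its first point.

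**Lemma 3.3** *With probability one, part 1 of Theorem 3.1 holds.*

**Proof** It suffices to reduce $K^A$. On input $u$, choose $j\in[8N]$ uniformly. Choose $r\in\{1,2,3\}$ so that each value has probability at least $\frac14$. Ask the solver about the instances for equation $j$ and for variable $i(j,r)$. Let $(b_1,b_2,b_3)$ be the label of the first answer, and let $b$ be the first bit of the label of the second. Accept if and only if
$$b_1\oplus b_2\oplus b_3\ne c_j\quad\text{or}\quad b_r\ne b.$$

*Case 1: $u\notin K^A$.* No decoy is active. So each $I_{u,q}$ consists of a single path from the all-zero string, along which $V$ rises by 1 at each step. Its only solution is the last node of that path. The table is planted, so this node has label $a_q(s)$, and $c=Hs$. The reduction therefore never accepts.

*Case 2: $u\in K^A$.* Here $c=c'$. Call $u$ *exceptional* if, for some $z\in\{0,1\}^N$, the strings $Hz$ and $c'$ differ in fewer than a quarter of their positions. By Hoeffding's inequality and a union bound over $z$, this has probability at most $2^Ne^{-N}$. These bounds have a finite sum over all $u$. So with probability one there are only finitely many exceptional strings, and we handle them by table lookup.

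Suppose $u$ is not exceptional, and fix a solver. Let $z_i$ be the first bit of the label of its answer for variable $i$. With probability at least $\frac14$ the chosen $j$ has $(Hz)_j\ne c_j$. For such a $j$, either the triple $(b_1,b_2,b_3)$ violates equation $j$, or $b_r\ne z_{i(j,r)}$ for some $r$. So the reduction accepts with probability at least $\frac1{16}$. $\Box$

## 4 The Hierarchy Remains Infinite

The proof has three stages. First, planted tables can be computed with few queries, so they give a machine almost no extra power. Second, if $u$ has a witness, then constant-depth circuits cannot tell its planted table from its scrambled table. Third, we replace the tables by planted ones, starting with the longest, and apply Theorem 2.4.

We will consider variants of $A$ in which some tables are *forced* to be planted, while the others obey Condition 3.2. In each variant, witnesses are evaluated relative to that variant. The same induction on length shows that the variants are well defined.

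**Lemma 4.1** *Let $E$ be a set of strings whose tables are forced to be planted, and fix their secrets. Then each oracle bit at a string of length $m\ge 1$ is computed by a decision tree of depth at most $m$ that queries only oracle bits outside the tables of $E$.*

**Proof** We use induction on $m$. A bit outside these tables takes one query. So consider a bit of the table of some $u\in E$, and put $\ell=|u|$. Then $\ell^2<m$.

The entries of $H$ and $c$ are constants. An entry at a node $(j,v)$ of question $q$ depends only on whether the line $\pi_{q,j}^{-1}(v)$ is active. To decide this we check at most one witness, which takes at most $\ell$ queries of length at most $\ell$. By induction, each of these is answered by a tree of depth at most $\ell$. (The empty string is never in the oracle.) The total depth is at most $\ell^2<m$. $\Box$

The lemma fails for tables that obey Condition 3.2, since their mode depends on whether *some* witness exists. The next lemma is what lets us ignore the mode.

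**Lemma 4.2** *Fix a depth $d$ and a polynomial $p$. The following holds for all large $\ell$. Let $|u|=\ell$, and fix any nonempty set of witnesses for $u$. Then, over the choice of the secret of $u$, every circuit of depth $d$ and size at most $2^{p(\ell)}$ accepts the planted table and the scrambled table with probabilities that differ by at most $15\cdot2^{-3\ell}$.*

**Proof** Put $\varepsilon=2^{-3\ell}$. For large $\ell$, Theorem 2.3 applies to the circuit with error $\varepsilon$ and $k=\lfloor\sqrt N\rfloor$. Let $D$ be the number of active decoys. Since there is a witness, $D\ge2^{8\ell}$. We compare four random tables.

- $T_0$ is the planted table.
- $T_1$ is the planted table with one change. For each question $q$, independently, we choose a uniformly random active decoy $t_q$ and exchange its label with that of the main line.
- $T_2$ has $c=Hs$, and each main line has label $y_{q,0}$.
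- $T_3$ is the scrambled table.

*Claim 1: The acceptance probabilities on $T_0$ and $T_1$ differ by at most $2\varepsilon$.*

Draw the secret and the decoys $t_q$. For each question $q$ introduce bits $\beta_{q,1},\dots,\beta_{q,N}$. Let $\tau_q$ be the transposition of $0$ and $t_q$, and put
$$\rho_{q,j}=\pi_{q,j}\circ\tau_q^{\,\beta_{q,1}+\dots+\beta_{q,j}}\qquad(0\le j\le N).$$
Define a table $T(\beta)$ as follows. It has $c=Hs$, and its lines are routed by the permutations $\rho_{q,j}$. For each active $t$, the node $(N,\pi_{q,N}(t))$ stores the label that line $t$ has in $T_0$.

Since $\tau_q$ exchanges two active lines, the set of nodes on active lines does not depend on $\beta$. For active $t$, the successor of $(j-1,\pi_{q,j-1}(t))$ is
$$\big(j,\ \pi_{q,j}(\tau_q^{\,\beta_{q,j}}(t))\big).$$
Likewise, a predecessor entry in layer $j$ depends only on $\beta_{q,j}$. The stored labels do not depend on $\beta$ at all. So once the secret and the $t_q$ are fixed, each bit of $T(\beta)$ is a constant or a literal in $\beta$. The circuit becomes a circuit in $\beta$ of no greater size or depth.

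For each fixed $\beta$, the permutations $\rho_{q,j}$ with $j\ge1$ are uniform and independent. They are also independent of $s$, the labels and the $t_q$. If $\sum_j\beta_{q,j}$ is even, every active line of question $q$ ends at its own label. If the sum is odd, lines $0$ and $t_q$ end at each other's labels. Hence $T(\beta)$ is distributed as $T_0$ when all the sums are even, and as $T_1$ when all are odd.

Choose $\beta$ uniformly subject to either of these two conditions. In both cases $\beta$ is $(N-1)$-wise independent. By Theorem 2.3, each of the two acceptance probabilities is within $\varepsilon$ of the one for uniform $\beta$. Averaging over the secret and the $t_q$ proves the claim.

*Claim 2: The statistical distance between $T_1$ and $T_2$ is at most $12\varepsilon$.*

Fix $s$ and the permutations. In both tables, the labels for different questions are independent. Consider the labels of the active lines of one question $q$. In $T_2$ they are uniform. In $T_1$ they are uniform, except that one randomly chosen active decoy has label $a_q(s)$.

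Let $X$ be the number of active decoys with label $a_q(s)$. The density of the second distribution with respect to the first is $8X/D$. Under the uniform distribution this has mean 1 and variance $7/D$. So the distance for one question is at most
$$\tfrac12\,\mathrm E\,|8X/D-1|\le\tfrac12\sqrt{7/D}\le\tfrac43\,2^{-4\ell}.$$
Summing over the $9\cdot 2^\ell$ questions proves the claim.

*Claim 3: The acceptance probabilities on $T_2$ and $T_3$ differ by at most $\varepsilon$.*

In $T_2$ the string $s$ affects only $c$. Fix all the permutations and labels. The circuit is then a circuit in $c$. In $T_3$ the string $c$ is uniform, and in $T_2$ it is $\lfloor\sqrt N\rfloor$-wise independent by Proposition 2.5. Theorem 2.3 proves the claim.

The three claims together give the bound $15\varepsilon$. $\Box$

A *$\Sigma_k$ predicate* $Q$ consists of $k$ alternating, polynomially bounded quantifiers followed by a deterministic polynomial-time oracle computation. Fix an input $x$. Suppose each oracle bit that can be queried is given by a decision tree of polynomial depth in some variables. Then the deterministic computation is itself a decision tree of polynomial depth in those variables. So $Q(x)$ is computed from them by a circuit of depth at most $k+2$, whose size is exponential in a polynomial.

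Let $A_n$ be the variant of $A$ in which the tables of all strings of length at least $n$ are forced to be planted.

**Lemma 4.3** *Let $Q$ be a $\Sigma_k$ predicate and $p$ a polynomial. The following holds for all large $n$. Let $|x|\le p(n)$, and fix $B$ and the secrets of all strings shorter than $n$. Then, over the remaining secrets,*
$$\big|\Pr[Q^A(x)]-\Pr[Q^{A_n}(x)]\big|\le20\cdot4^{-n}.$$

**Proof** Let $m\ge n$ be a bound, polynomial in $n$, on the lengths of the queries of $Q$ on $x$. List the strings with lengths between $n$ and $m$ as $u_1,\dots,u_r$, in order of nonincreasing length. Let $A^{(i)}$ be the variant in which the tables of $u_1,\dots,u_i$ are forced to be planted. Then $A^{(0)}=A$, and $A^{(r)}$ agrees with $A_n$ on all strings of length at most $m$.

We compare $A^{(i-1)}$ with $A^{(i)}$. Put $u=u_i$, and fix every secret except that of $u$. The table of a string $u'\ne u$ with $|u'|\le|u|$ does not depend on the table of $u$. So it is now fixed, and it is the same in both oracles. The set of witnesses of $u$ is also fixed and the same in both.

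If this set is empty, the two oracles are equal. Otherwise the table of $u$ is scrambled in $A^{(i-1)}$ and planted in $A^{(i)}$.

All tables of strings $u'$ with $|u|<|u'|\le m$ are forced to be planted in both oracles. By Lemma 4.1, every bit that $Q$ can query is therefore computed from the table of $u$ by a decision tree of depth at most $m$. The trees are the same for both oracles. So a single circuit of depth at most $k+2$ computes $Q(x)$ from the table of $u$ in both cases. Its size is $2^{\mathrm{poly}(n)}$, and $n\le|u|$.

By Lemma 4.2, the two acceptance probabilities differ by at most $15\cdot2^{-3|u|}$. This bound survives averaging over the secrets that we fixed. Summing over $i$ gives at most
$$\sum_{\ell\ge n}2^\ell\cdot15\cdot2^{-3\ell}=20\cdot4^{-n}.\qquad\Box$$

**Lemma 4.4** *With probability one, part 2 of Theorem 3.1 holds.*

**Proof** Fix $k$ and put $d=k+3$. Define a language $L_d$ as follows. An input consists of $1^n$ together with the gate types and binary fan-ins of a regular read-once formula of depth $d$ with at most $2^n$ variables. Set its $i$th variable to 1 exactly when the $i$th string of length $n$ is in $B$. The input is in $L_d$ if the formula evaluates to 1. Using one quantifier for each level of the formula, we see that $L_d\in\mathrm{PH}^A$.

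Call $n$ *suitable* if $n=\lceil\log_2 M\rceil$ for one of the values $M$ in Theorem 2.4. For suitable $n$, let $x_n$ be the input that describes the corresponding formula. Its length is $O(n)$.

Fix a $\Sigma_k$ predicate $Q$. Let $G_n$ be the event that $Q^A(x_n)$ holds if and only if $x_n\in L_d$. By the *history below $n$* we mean the part of $B$ at lengths less than $n$, together with the secrets of the strings shorter than $n$. This history determines the tables of all strings shorter than $n$. It also determines $A$ on all strings of length at most $n$.

*Claim: For all large suitable $n$, and every history below $n$, the conditional probability of $G_n$ is at most $\frac23$.*

Membership of $x_n$ in $L_d$ depends only on $B$. So by Lemma 4.3, replacing $A$ with $A_n$ changes the conditional probability by at most $20\cdot4^{-n}$.

Now fix, in addition, all remaining secrets and all bits of $B$ other than the $M$ bits that the formula reads. By Lemma 4.1, each bit of $A_n$ that $Q$ can query is computed from those $M$ bits by a decision tree of depth polynomial in $n$. Hence $Q^{A_n}(x_n)$ is computed from them by a circuit of depth at most $k+2=d-1$ and size $2^{\mathrm{poly}(n)}$.

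Since $M>2^{n-1}$, this size is at most $2^{M^\delta}$ for large $n$. The $M$ bits are still uniform. By Theorem 2.4, the circuit agrees with the formula with probability at most $\frac12+o(1)$. This proves the claim.

Choose large suitable lengths $n_1<n_2<\cdots$ such that $n_{j+1}$ exceeds the length of every query of $Q$ on $x_{n_1},\dots,x_{n_j}$. Then the history below $n_{j+1}$ determines the events $G_{n_1},\dots,G_{n_j}$. By the claim, the first $j$ of these events all occur with probability at most $(2/3)^j$. So the probability that $Q^A$ defines $L_d$ is zero.

There are only countably many pairs $(k,Q)$. Thus, with probability one, $L_{k+3}\notin\Sigma_k^{\mathrm p,A}$ for every $k$. $\Box$

Lemmas 3.3 and 4.4 together prove Theorem 3.1.

## 5 Comparing the Power of the Reductions

The reduction in Theorem 3.1 is only slightly stronger than reductions that do collapse the hierarchy. The arguments in the next proposition are standard. We include them to show that the theorem is tight.

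**Proposition 5.1** *Let $X$ be any oracle and let $R\in\mathrm{TFNP}^X$. Then $\mathrm{PH}^X$ collapses if $K^X$ reduces to $R$ in any of the following ways:*

1. *by an $(a,b)$-reduction, with constants $a<b$, that makes one query to the solver;*
2. *by a randomized reduction that, for every solver, never errs and gives an answer with probability at least $\frac12$;*
3. *by a deterministic reduction with polynomial advice that is correct for every solver.*

**Proof** For part 1, consider the following protocol. The verifier runs the reduction with private coins and sends its query to the prover. The verifier accepts if the reply is a valid solution and the reduction rejects.

On a fixed input, a deterministic prover is a function of the query. Replacing its invalid replies with valid ones turns it into a solver and does not lower its chance of success. So members of $K^X$ are accepted with probability at most $1-b$, while an honest prover has nonmembers accepted with probability at least $1-a$. Hence $\mathrm{coNP}^X\subseteq\mathrm{AM}^X$ [GS86], and the hierarchy collapses [BHZ87].

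For parts 2 and 3, a nondeterministic machine guesses the coins, if any, and a valid solution to each query. It uses the same solution whenever a query is repeated. These guesses extend to a solver, so any answer that results is correct. Some sequence of guesses gives an answer. Thus $\mathrm{NP}^X=\mathrm{coNP}^X$ in part 2. In part 3 we get $\mathrm{coNP}^X\subseteq\mathrm{NP}^X/\mathrm{poly}$, which collapses the hierarchy [Yap83].

All the results cited in this proof relativize. $\Box$

By part 3, the coins of our reduction cannot be replaced with advice. Amplification does make the error exponentially small for each solver. But there are too many solvers for one choice of coins to work for all of them.

Theorem 3.1 also shows that the consequence found by Mahmoody and Xiao is compatible with an infinite hierarchy. Recall that an *instance checker* for a language is given an input $u$ and access to an arbitrary fixed program $\Pi$. If $\Pi$ decides the language on all inputs, the checker must report "correct" with probability at least $\frac23$. If $\Pi(u)$ is wrong, it must report "faulty" with probability at least $\frac23$.

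**Corollary 5.2** *There is an oracle $A$ relative to which the polynomial hierarchy is infinite and the following hold.*

1. *Every problem in $\mathrm{TFNP}^A$ can be solved in probabilistic polynomial time, with high probability, using any solver for $\mathrm{UniqueEOPL}^A$.*
2. *The $\mathrm{NP}^A$-complete set $K^A$ has an instance checker.*

**Proof** Take $A$ from Theorem 3.1. For part 1, find a solution by prefix search with queries to $K^A$, and answer each query with the amplified reduction.

Part 2 follows the argument of [MX10]. If $\Pi(u)=1$, the checker uses $\Pi$ to search for a witness, and reports "correct" exactly when it finds one.

If $\Pi(u)=0$, the checker runs the amplified reduction and answers each solver query by prefix search with $\Pi$. It reports "faulty" if some search fails to produce a valid solution or if the reduction accepts. Otherwise it reports "correct."

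A correct program is never called faulty. For any program, the successful searches define a partial function that extends to a solver. So if $u\in K^A$, then with high probability either a search fails or the reduction accepts. $\Box$

## 6 Conclusions and Open Problems

Totality rules out NP-hardness under deterministic reductions, under zero-error reductions, and under randomized reductions with one query, unless the polynomial hierarchy collapses. We have shown that, relative to an oracle, it gives no such protection against two queries with one-sided error. This holds even for UEOPL. In particular, a proof that Nash equilibrium is not NP-hard under randomized reductions unless the hierarchy collapses must use a nonrelativizing step.

Whether the collapse follows in the unrelativized world remains open. We also do not know whether our barrier extends to arguments based on arithmetization. Our proof depends on Theorem 2.3, which says nothing about circuits that can read a low-degree extension of the tables.

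Finally, our solvers are functions, as is usual for oracle reductions. One could instead let a solver remember earlier queries and change its answers accordingly. Such a solver is a prover in an interactive proof. With a constant number of rounds, the argument for part 1 of Proposition 5.1 again gives a collapse. Is there an oracle relative to which the hierarchy is infinite and TFNP is NP-hard under reductions that use polynomially many rounds and are correct even against solvers with memory?
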